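# First-order phase transitions for the many-colour Widom–Rowlinson model and the nearest-neighbour Strauss process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two classical Gibbs point processes have a first-order phase transition in every dimension $d\ge2$. The first is the Widom–Rowlinson model with a large number $q$ of colours, where $q$ ordered phases coexist with a disordered one. The second is the $K$-nearest neighbour Strauss process, or Geyer's saturation process, at low temperature. In both models one of the competing ground states is governed by an unsolved packing problem, so Pirogov–Sinaĭ theory is not available. We replace the Peierls condition on energies by an inequality between partition functions, which we verify without knowing that ground state.

## 1 Introduction

The equilibrium states of a continuum particle system are the solutions of the Dobrushin–Lanford–Ruelle (DLR) equations. There is only one at small activity; see [12] for recent bounds. A first-order phase transition takes place when two stationary solutions have different intensities, and the pressure then has a corner.

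Few such transitions are known. Ruelle [19] treated the two-colour model of Widom and Rowlinson [21]; see also [4]. Lebowitz, Mazel and Presutti [15] and He, Jauslin, Lebowitz and Peled [13] treated interactions of Kac type. A radial pair potential of infinite range with a transition is constructed in [17]. Dereudre and Renaud-Chan [8] obtained a transition for saturated interactions satisfying a Peierls condition, the two phases being close to the empty and to the fully occupied configuration.

Two standard models have remained out of reach. The first is the Widom–Rowlinson model with $q$ colours, the basic continuum Potts model. Georgii and Häggström [9] proved that its colour symmetry is broken at large activity. For large $q$ the onset of order is expected to be discontinuous, by analogy with the Kotecký–Shlosman theorem [14] and on numerical grounds [10]. To our knowledge, this has been proved only for lattice versions and, by De Masi, Merola, Presutti and Vignaud [6], for weak long-range potentials close to mean field.

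The second is the $K$-nearest neighbour Strauss process [11], the first example of a saturated interaction in [8]. Its Peierls condition could not be verified there, and simulations were reported to point to the absence of a transition.

The difficulty is the same in both cases. A nearly Poissonian fluid competes with a phase resembling hard spheres near close packing. Densest packings are unknown in most dimensions, and it is open whether hard spheres in $\mathbb R^d$ have any phase transition [3]. No expansion around such a phase is available.

We prove that both models have a first-order transition. To remove a contour, we fill the region next to it with an independent sample of a Gibbs measure. An entropy inequality shows that this loses nothing, whatever the shape of the region. The main work is to obtain a gain proportional to the size of the contour.

The tiles and contours are adapted from [8] and from Pirogov–Sinaĭ–Zahradník theory [22]. The entropy inequality is a form of strong subadditivity and of Shearer's lemma [18, 5]. Filling a set with a random translate of a densest packing is a classical averaging argument, used for example in [2]. We also use Matérn's thinning by random priorities [16], which is the device behind the Caro–Wei bound.

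Our thresholds in $q$ and $\beta$ are not explicit, and we do not decide whether the low-density phase is a crystal. The method does not cover the Lennard-Jones potential or the ordinary Strauss process.

Section 2 introduces the models and the contours, and Section 3 states the results. Section 4 proves a general contour estimate. Section 5 verifies its hypothesis and deduces the two transitions.

## 2 Definitions and models

### 2.1 Setting and notations

Throughout, $d\ge2$, balls $B(x,r)$ are open, and $|\cdot|$ denotes volume or cardinality. Two distinct points are *neighbours* if their distance is less than $1$. The *clusters* of a set are its connected components for this relation. We write $n_x(\omega)$ for the number of neighbours of $x$ in $\omega$, and
$$E(X)=\bigcup_{x\in X}B(x,1).$$
Finite configurations are integrated against $d\omega=\sum_n dx_1\cdots dx_n/n!$, with a sum over colours when there are any.

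A *packing* is a set without neighbours, and $\rho$ is the maximal number of points per unit volume of a packing. By averaging and compactness, there is an isometry-invariant random packing of intensity $\rho$.

### 2.2 Interactions

Both models give a finite set $\omega$ the weight $z^{|\omega|}q^{G(\omega)}$. We put $L=\ln q$ and assume $z\ge1$.

1. **Widom–Rowlinson model.** Points carry colours in $\{1,\dots,q\}$, each colour has activity $z$, and neighbours must have the same colour. After summing over colours, $G(\omega)$ is the number of clusters. For this model we set $K=\kappa=1$.

2. **$K$-nearest neighbour Strauss model.** The Hamiltonian is $\sum_{x\in\omega}\min(K,n_x)$, with range and strength scaled to $1$. At activity $\tilde z$ and inverse temperature $\beta$,
$$q=e^\beta,\qquad z=\tilde z e^{-\beta K},\qquad G(\omega)=\sum_{x\in\omega}(K-n_x)_+ .$$
We set $\kappa=\max_n (n+1)(K-n)=\lfloor (K+1)^2/4\rfloor$.

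Let $Z(U)=\int_{\omega\subset U}z^{|\omega|}q^{G(\omega)}d\omega$. The function $G$ is nonnegative, subadditive, and bounded on configurations in a unit cube. It is additive over parts at distance at least $1$. Hence the pressure $p=\lim|\Delta|^{-1}\ln Z(\Delta)$ exists along cubes, and $z\le p\le z+CL$.

We divide the points into *solvent* and *solute*. In the first model the solvent is colour $1$ and the other colours are solute. In the second we write $q^{(K-n)_+}=1+f(n)$, and give weight $z$ to a solvent point and $zf(n_x)$ to a solute point. For $K=1$ this is the Asakura–Oosawa mixture [1] with equal diameters.

In both cases the weight of a typed configuration is submultiplicative, and it is multiplicative over parts at distance at least $1$. If $X$ is the solute, then:

> **(S)** Adding a solvent point multiplies the weight by $z$ outside $E(X)$, and by at most $z/q$ inside $E(X)$.

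Let $\Phi_U(X)$ be the weight of $X$ after integrating over all solvent configurations in $U$. Thus $Z(U)=\int_{X\subset U}\Phi_U(X)\,dX$.

### 2.3 Gibbs point processes

A *Gibbs measure* is a stationary solution $\nu$ of the DLR equations, and $I(\nu)$ is its intensity. The interactions have finite range and bounded Papangelou intensity, so the following facts are standard [7, 9]. Gibbs measures exist and decompose into ergodic Gibbs measures. For $z$ in a compact interval, the pairs $(z,\nu)$ form a compact set for local convergence, on which $I$ is continuous.

For any boundary condition, the partition function of a cube $\Delta$ is at least the free partition function of $\Delta$ with a unit layer removed. By submultiplicativity, the typed configuration in $\Delta$ therefore has, under $\nu$, a density at most
$$e^{o(|\Delta|)}\times\text{weight}/Z(\Delta).\tag{2.1}$$
Jensen's inequality gives $tI(\nu)\le p(ze^t)-p(z)$ for all real $t$. So two Gibbs measures with different intensities force $p$ to be non-differentiable.

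### 2.4 Contours

We use the tiles $T_i=10(i+[0,1)^d)$, identified with $i\in\mathbb Z^d$. Two tiles are adjacent when $\|i-j\|_\infty=1$. For a set $A$ of tiles:

- $\widehat A$ is their union;
- $A^+$ is $A$ together with the adjacent tiles;
- $|\partial A|$ is the number of adjacent pairs with exactly one member in $A$;
- $\operatorname{diam}A$ is the side, counted in tiles, of the smallest cube containing $A$.

Given the solute $X$, a tile is *near* if it is within sup-distance $2$ of a tile meeting $X$, and *deep* otherwise. It is *open* if $|T_i\setminus E(X)|\ge1/z$. Deep tiles and the tiles adjacent to them are open. A *contour* is a connected component of the set of open near tiles.

For $\gamma\subset O\subset\mathbb Z^d$ and a cube $\Delta$ made of tiles, let $\mathcal X(\gamma,O)$ be the set of $X\subset\Delta$ such that $O$ is a union of open components and $\gamma$ is the set of near tiles of $O$. Put
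$$\psi=10^d(p-z)\ge0 .$$

**Definition 2.1.** The *Peierls-like condition* $(\mathrm P_g)$ holds if there is $R$ such that, for all $\Delta,\gamma,O$ with $\widehat\gamma$ at distance at least $R$ from $\Delta^c$,
$$\int_{\mathcal X(\gamma,O)}\Phi_\Delta(X)\,dX\le e^{-g|\gamma|-\psi|D|}\,Z(\Delta),$$
where $D$ is the set of tiles of $O\setminus\gamma$ contained in $\Delta$.

## 3 Results

The first result says that $(\mathrm P_g)$ makes contours rare in every Gibbs measure.

**Theorem 1.** *There is $g_0=g_0(d)$ such that, if $(\mathrm P_g)$ holds with $g\ge g_0$, each of the following events has probability at most $e^{-gn/5}$, for every Gibbs measure and every $n\ge1$.*

*(a) Tile $0$ lies in a finite open component of diameter at least $n$.*

*(b) There is an infinite open component, and tile $0$ lies in a connected set of near tiles of diameter at least $n$.*

The next two theorems are our main results. Their error terms are uniform over Gibbs measures.

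**Theorem 2.** *Consider the Widom–Rowlinson model in dimension $d\ge2$. There are $c,n_0>0$ and $\lambda_*\in[\rho,\,1/|B(0,\frac12)|]$ such that, for every large $q$, the pressure is non-differentiable at some activity*
$$z_c=(\lambda_*+o(1))\ln q .$$
*At $z_c$ every ergodic Gibbs measure is of one of the following two kinds, and both kinds occur.*

- ***Ordered.*** *The intensity is $(1+o(1))z_c$. There is one colour such that a given tile contains a point of another colour with probability at most $q^{-c}$.*
- ***Disordered.*** *The intensity is at most $\big(\frac1{2^d-1}+o(1)\big)z_c$. A cube of side $n_0$ contains two different colours with probability at least $1-1/q$.*

*In particular, at least $q+1$ ergodic Gibbs measures coexist at $z_c$.*

**Theorem 3.** *Consider the $K$-nearest neighbour Strauss model with $K\ge1$ and $d\ge2$. For every large $\beta$, the pressure is non-differentiable at some activity*
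$$\tilde z_c=(\kappa\rho+o(1))\,\beta e^{\beta K}.$$
*At $\tilde z_c$ every ergodic Gibbs measure has intensity either $(\kappa\rho+o(1))\beta$ or $o(\beta)$, and both cases occur. In the second case the process has a stationary thinning that is a packing of intensity $\rho-o(1)$.*

## 4 Proof of Theorem 1

In this section constants depend only on $d$.

### 4.1 Droplets

We use the following fact [20]: if a set $H$ of tiles and its complement are both connected, then $H^+\setminus H$ is connected.

Let $O$ be an open component. The fact applies to each component $H$ of $O^c$, and $H^+\setminus H$ consists of near tiles of $O$. Let $V$ be a component of the complement of the deep part of $O$. Rerouting paths along the sets $H^+\setminus H$ gives:

> **(T)** The set $V\cap O$ is a single contour, and $V\setminus O$ is the union of the components of $O^c$ adjacent to it. If $V$ is finite, it has the same diameter as this contour.

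The last assertion holds because the tiles of $V$ adjacent to $V^c$ belong to $O$.

A *droplet* is a finite nonempty solute configuration whose infinite open component $O$ contains exactly one contour $\gamma$. Its *shape* is $a=(\gamma,V)$, where $V=\gamma\cup O^c$. For a finite $V$ as in (T), the configuration $X\cap\widehat V$ is a droplet of shape $(V\cap O,V)$.

We have $|V|\le|\gamma|^d$ and $|\partial V|\le3^d|\gamma|$. Since $\gamma$ is connected and $V\setminus\gamma$ is a union of components of $\gamma^c$, at most $C^m$ shapes satisfy $0\in V$ and $|\gamma|=m$. Define
$$\zeta(a)=e^{-z|\widehat V|}\int_{X\text{ of shape }a}\Phi_{\widehat V}(X)\,dX .$$

Shapes are *compatible* if their sets $V$ are disjoint and non-adjacent. For a finite set $D$ of tiles, let $\Xi(D)$ be the sum of $\prod\zeta(a)$ over compatible families with all $V\subset D$.

A compatible family of droplets can be recovered from its union. Indeed, the infinite open component of the union is the complement of $\bigcup(V\setminus\gamma)$, and (T) returns the sets $V$. The weights factorize, so $e^{z|\widehat D|}\Xi(D)\le Z(\widehat D)$. Along cubes $\Lambda$ of tiles, this gives
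$$\limsup|\Lambda|^{-1}\ln\Xi(\Lambda)\le\psi.\tag{4.1}$$

**Lemma 4.1.** *Under $(\mathrm P_g)$, $\zeta(a)\le e^{\psi|V|-g|\gamma|}$.*

*Proof.* Place $N$ compatible translates of $a$ periodically in a large cube $\Delta$, away from its boundary, with $N/|\Delta|$ bounded below. Apply $(\mathrm P_g)$ to the union of their contours, with $O$ the complement of the translates of $V\setminus\gamma$. We obtain
$$\big(\zeta(a)e^{-\psi|V|+g|\gamma|}\big)^N\le e^{-p|\Delta|}Z(\Delta)=e^{o(N)}.\qquad\square$$

The next lemma extends (4.1) to arbitrary regions.

**Lemma 4.2.** *Under $(\mathrm P_g)$ with $g$ large, $\ln\Xi(D)\le\psi|D|+|\partial D|$ for every finite $D$.*

*Proof.* For $i\in D$,
$$\Xi(D)\le\Xi(D\setminus\{i\})+\sum_{a:\,i\in V\subset D}\zeta(a)\,\Xi(D\setminus V).$$
If $\psi\ge1$, induction gives $\Xi(D)\le e^{\psi|D|}$, because $e^{-1}+\sum_{a:\,i\in V}e^{-g|\gamma|}\le1$.

Suppose that $\psi<1$, and let $D$ be a counterexample of minimal size. In the random family with partition function $\Xi(D)$, shape $a$ occurs with probability
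$$\pi_a\le\zeta(a)\,\Xi(D\setminus V)/\Xi(D)\le e^{-g|\gamma|+|\partial V|}\le e^{-g|\gamma|/2}.$$
Order the shapes, and let $h_a$ be the Shannon entropy of the indicator of $a$ given the earlier indicators. With $s_a=h_a+\pi_a\ln\zeta(a)$, we have $\ln\Xi(D)=\sum_as_a$. Moreover $s_a\le C\sqrt{\pi_a}+\pi_a|V|$. For large $g$ it follows that
$$\sum_a|V^+|\,(s_a)_+\le|D|.\tag{4.2}$$

For each $k\in\mathbb Z^d$, take an independent copy of the random family, translated by $k$, and an independent uniform priority. Call shape $a$ of copy $k$ *eligible* if $k$ has the highest priority among all $k'$ such that $D+k'$ meets $V^++k$. This has probability $1/|V^+-D|$, where $V^+-D$ is the set of differences.

The shapes that are both present and eligible form a compatible family. Given the priorities, the entropy of their indicators is at least the sum of $h_a$ over eligible shapes, because conditioning on less increases entropy. Use the copies contained in a large cube $\Lambda$ as a trial distribution for $\Xi(\Lambda)$. The Gibbs variational inequality and (4.1) give
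$$\psi\ge\sum_a\frac{s_a}{|V^+-D|}.$$
Since $V^+$ is connected, $|D|\le|V^+-D|\le|D|+|V^+||\partial D|$. By (4.2),
$$\ln\Xi(D)-\psi|D|\le\sum_as_a\Big(1-\frac{|D|}{|V^+-D|}\Big)\le|\partial D|,$$
a contradiction. $\square$

### 4.2 Proof of Theorem 1

Let $X$ lie in a cube $\Delta_0$, and let $\Delta$ be $\Delta_0$ enlarged by a sufficiently large fixed margin. Let $\gamma_n(X)$ be the union of the contours of diameter at least $n$, and $O_0$ the union of the open components meeting it.

Every other contour in $O_0$ corresponds to a finite set $V$ in (T). To see this, note that an infinite $V$ occurs only for the outer contour of a finite component, which has the diameter of that component. Each of these finite sets has diameter less than $n$ and is surrounded by deep tiles of its own component. It therefore meets no other component of $O_0$, and the corresponding droplets are compatible.

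Remove these droplets, and let $O$ be the union of $O_0$ with their sets $V$. The remaining configuration belongs to $\mathcal X(\gamma_n(X),O)$. The removed droplets lie in the set $D$ of Definition 2.1, and integrating over them gives a factor at most $\Xi(D)$.

Given $\gamma_n(X)=\gamma$, there are at most $2\cdot C^{|\gamma|}$ choices for $O$, and $|\partial D|\le3^d|\gamma|+o(|\Delta|)$. Lemma 4.2 and $(\mathrm P_g)$ yield
$$\int_{X\subset\Delta_0,\ \gamma_n(X)=\gamma}\Phi_\Delta(X)\,dX\le e^{-(g-C)|\gamma|+o(|\Delta|)}Z(\Delta).$$
Each component of $\gamma$ has at least $n$ tiles. Summing over $\gamma$ and using (2.1), we get
$$\ln\mathbb E_\nu\, e^{|\gamma_n(X\cap\Delta_0)|}\le10^{-d}|\Delta|\,e^{-gn/4}+o(|\Delta|).$$
Belonging to a contour of diameter at least $n$ is a local event. By Jensen's inequality and stationarity, its probability for a given tile is at most $e^{-gn/4}$. In particular, all contours are finite almost surely.

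In case (a), the outer contour of the component has some diameter $m\ge n$ and passes within distance $m$ of $0$.

In case (b), apply (T) to the infinite component. The connected set of near tiles lies in one of the sets $V$. This set has a finite boundary and an infinite complement, so it is finite because $d\ge2$. Its contour again has some diameter $m\ge n$ and passes within distance $m$ of $0$.

Both probabilities are at most $\sum_{m\ge n}(2m+1)^de^{-gm/4}\le e^{-gn/5}$. $\square$

## 5 Proofs of Theorems 2 and 3

### 5.1 Filling a region with a Gibbs measure

Let $\omega$ be the uncoloured configuration under a Gibbs measure $\nu$, and $\omega_U=\omega\cap U$. Let $\bar G$ be the intensity of finite clusters in the first model, and the mean of $\sum_x(K-n_x(\omega))_+$ per unit volume in the second.

Assign to each point the inverse size of its cluster, respectively $(K-n_x)_+$. These values can only increase when other points are deleted, so $\mathbb E\,G(\omega_U)\ge\bar G|U|$. For a cube, the difference is of surface order.

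Let $H(U)$ be the relative entropy of $\omega_U$ with respect to the Poisson process of intensity $z$.

**Lemma 5.1.** *For every bounded Borel set $U$ and every bounded measurable $F$,*
$$z|U|-H(U)\ge(p-L\bar G)|U|,\tag{5.1}$$
$$\ln\int_{\xi\subset U}z^{|\xi|}q^{G(\xi)}e^{F(\xi)}d\xi\ \ge\ p|U|+L\big(\mathbb E\,G(\omega_U)-\bar G|U|\big)+\mathbb E\,F(\omega_U).\tag{5.2}$$
*In particular, $Z(U)\ge e^{p|U|}$.*

*Proof.* By (2.1), the specific relative entropy $h$ is at most $z+L\bar G-p$.

Suppose first that $U$ is a finite union of dyadic cubes of equal size, and apply the chain rule in lexicographic order. By convexity, each conditional relative entropy is at most the one given the whole lexicographic past. The latter equals $h$ times the volume of the cube. Hence $H(U)\le h|U|$.

This bound passes to open sets by increasing limits, and to Borel sets by monotonicity of $H$. That proves (5.1), and (5.2) follows from the Gibbs variational inequality. $\square$

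We also need an elementary bound. Suppose that $U$ contains $n$ sets of diameter less than $1$ and volume at least $1/z$, at mutual distances at least $1$. Putting $\lceil K/2\rceil$ points in each gives
$$Z(U)\ge(q^\kappa/K!)^n.\tag{5.3}$$

### 5.2 A strict packing inequality

By averaging, every bounded Borel set $W$ contains a packing of at least $\rho|W|$ points. We improve this when $W$ has a large boundary. Call a tile *$v$-mixed* for $W$ if the tiles within sup-distance $3$ of it contain volume at least $v$ of both $W$ and $W^c$.

Let $\sigma_s$ be the uniform probability measure on the sphere of radius $s$. Since $d\ge2$,
$$|\hat\sigma_1(\xi)|\le C|\xi|^{-1/2},\qquad 1-\hat\sigma_1(\xi)\ge c\min(1,|\xi|^2).$$
By Plancherel's formula, the first bound gives $\langle1_A,\sigma_s*1_A\rangle\le C(T^d|A|^2+T^{-1/2}|A|)$ for $s,T\ge1$. Thus
$$\sup_{s\ge1}\langle1_A,\sigma_s*1_A\rangle=o(|A|)\quad\text{as }|A|\to0.\tag{5.4}$$
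The second bound gives, for $s\ge\eta$,
$$\langle1_{W^c},\sigma_s*1_W\rangle\ge c_\eta\iint_{|y-y'|\le70\sqrt d}|1_W(y)-1_W(y')|\,dy\,dy'\ge c_{\eta,v}\,\#\{v\text{-mixed tiles}\}.\tag{5.5}$$

**Lemma 5.2.** *For all $v,M>0$ there are $c,\delta>0$ with the following property. If a bounded Borel set $W$ has at least $n$ $v$-mixed tiles and $|W|\le Mn$, then $W$ contains at least $\rho|W|+cn$ points at mutual distances at least $1+\delta$.*

*Proof.* Choose $R$ large, and then an integer $k$ large. Partition space into cubes $Q$ of side $R$. Let $m_Q$ count the mixed tiles whose centres lie in the concentric cube of side $R/2$. After shifting the partition, $\sum m_Q\ge2^{-d}n$. Let $\chi_Q$ be $8/R$-Lipschitz, vanish outside $Q$, and equal $1$ on the concentric cube $Q'$ of side $3R/4$.

By averaging over pairs of points, there is a vector $u$ with $|u|\le70\sqrt d$ such that $|1_W(\cdot+u)-1_W|$ has integral at least $c_1m_Q$ over the neighbourhoods of these tiles. Here $c_1$ depends only on $v$ and $d$. Cutting $u$ into $k$ equal steps gives
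$$\int_{Q'}|1_W(y+u/k)-1_W(y)|\,dy\ge c_1m_Q/k .$$
For $0\le t\le1/k$, the map $\tau_Q(y)=y+t\chi_Q(y)u$ is a homeomorphism of $Q$. Its displacement is $\delta$-Lipschitz, where $\delta=560\sqrt d/(kR)$. By continuity, we can choose $t$ so that $A_Q=W\triangle\tau_Q^{-1}(W)$ has volume exactly $c_1m_Q/k$.

Let $Y$ be an isometry-invariant packing of intensity $\rho$, dilated by $1+3\delta$. By isotropy and (5.4), the expected number of pairs of distinct points of $Y$ in $A_Q$ is $o(|A_Q|)$ as $k\to\infty$. So $A_Q$ contains exactly one point with probability at least $\rho|A_Q|/2$.

In each cube, apply $\tau_Q$ to $Y$ if this puts more points into $W$. The combined displacement is $\delta$-Lipschitz, so distances remain at least $1+\delta$. Since $\max(a,b)=\frac12(a+b)+\frac12|a-b|$, the expected number of points in $W$ is at least
$$\rho(1-C\delta)|W|+\frac\rho4\sum_Q|A_Q|\ \ge\ \rho|W|+\frac nk\Big(2^{-d-2}\rho c_1-\frac{CM}R\Big).$$
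The bracket is positive for large $R$. $\square$

### 5.3 The limit $q\to\infty$

A *state* is the law of a stationary pair $(S,P)$, where $S$ is a closed set and $P\subset S$ is a packing, subject to the following constraint.

- For Widom–Rowlinson, distinct points of $P$ lie in distinct clusters of $S$.
- For Strauss, each ball $B(x,1)$ with $x\in P$ contains at most $K$ points of $S$.

The states form a compact set for weak convergence in the Fell topology. Let $\varphi=\mathbb P(0\in S)$, and let $r$ be the intensity of $P$. A state is *optimal* at $\lambda>0$ if it attains
$$p_0(\lambda)=\sup(\lambda\varphi+\kappa r).$$
Almost every ergodic component of an optimal state is optimal.

The *sea* is the state $S=\mathbb R^d$, $P=\emptyset$. A state is *close-packed* if $r=\rho$, $E(P)=\mathbb R^d$, and each ball $B(x,1)$ with $x\in P$ contains at most $K$ points of $S$. The sea and a densest packing show that $p_0(\lambda)\ge\max(\lambda,\kappa\rho)$.

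**Lemma 5.3.** *An ergodic optimal state is the sea or is close-packed, with one further possibility in the Widom–Rowlinson model. In that third case some points of $P$ have neighbours in $S$, and $\varphi\le1/(2^d-1)$.*

*Proof.* Suppose first that the model is Strauss, or that no point of $P$ has a neighbour in $S$. Let $e$ be the volume fraction of $E(P)$. Then $\varphi\le1-e$.

If $0<e<1$, then for some $v$ the $v$-mixed tiles for $E(P)^c$ have positive density, with positive probability. Apply Lemma 5.2 to $\Delta\setminus E(P)$ for large cubes $\Delta$, and add the resulting points to $P$. This shows that $r+\rho(1-e)<\rho$. Hence
$$\lambda\varphi+\kappa r<\lambda(1-e)+\kappa\rho e\le\max(\lambda,\kappa\rho).$$
So an optimal state has $e\in\{0,1\}$. If $e=0$, it is the sea. If $e=1$, then $\varphi=0$ and $r=\rho$. In that case $E(P)=\mathbb R^d$, since otherwise a positive density of points could be added to $P$. The argument also shows that $p_0(\lambda)=\max(\lambda,\kappa\rho)$ for Strauss.

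In the remaining case $r>0$, so $\varphi<1$. By the mass-transport principle, the points of $P$ lie in bounded clusters. Let $(S',P')$ be an independent copy, uniformly rotated. Given the union $A$ of an equivariant family of clusters of $S$, we form a new state as follows. Replace $A$ by $A\cap S'$, and mark one point in each nonempty intersection of a cluster of $A$ with a bounded cluster of $S'$.

First let $A$ be the union of the unbounded clusters, and suppose that its volume fraction $\varphi_\infty$ is positive. The points of $P'$ in $A$ give marks of intensity $r\varphi_\infty$. Further marks come from the points of $P'$ outside $A$ having a neighbour in $A\cap S'$. These have positive intensity, because $1_A$ is not invariant under almost every translation of a given length. The value therefore increases by more than $(\lambda\varphi+r-\lambda)\varphi_\infty\ge0$, a contradiction. Hence $\varphi_\infty=0$.

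Let $\varphi(t)$ be the volume fraction of the bounded clusters of volume at most $t$. If $\varphi>1/(2^d-1)$, we can choose $t$ such that $(2^d-1)\varphi(t)>1$ and bounded clusters of volume at least $t$ exist. Let $A$ be their union, and $C$ one of them.

The translates of a compact set $C'$ that meet $C$ have measure $|C-C'|\ge|C|$. If $|C'|\le t$, the Brunn–Minkowski inequality improves this to $|C|+(2^d-1)|C'|$. The expected new value of $C$ is thus at least
$$\lambda\varphi|C|+r|C|+(2^d-1)\varphi(t)>\lambda|C|+1 .$$
This again contradicts optimality. $\square$

Define $\lambda_*=\sup\kappa r/(1-\varphi)$, over states with $\varphi<1$. For $\lambda>\lambda_*$ only the sea is optimal, and for $\lambda<\lambda_*$ it is not optimal. For Strauss, $\lambda_*=\kappa\rho$. For Widom–Rowlinson, the sets $C+B(0,\frac12)$ are disjoint as $C$ ranges over the clusters. This gives $\varphi+r|B(0,\frac12)|\le1$, so $\rho\le\lambda_*\le1/|B(0,\frac12)|$.

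We associate a state with a Gibbs measure by setting $S=\omega$ and choosing $P$ as follows.

- For Widom–Rowlinson, $P$ consists of one uniformly chosen point in each finite cluster.
- For Strauss, give the points independent uniform priorities. Then $P$ consists of the points with $n_x<K$ that outrank all their neighbours.

In both cases $\bar G\le\kappa r$.

**Lemma 5.4.** *Let $q\to\infty$ and $z/L\to\lambda>0$, and suppose that the states associated with Gibbs measures $\nu$ converge. Then the limit is optimal, $p/L\to p_0(\lambda)$, and $I(\nu)/z\to\varphi$.*

*Proof.* We first show that $\liminf p/L\ge p_0(\lambda)$. For Strauss this follows from $p\ge z$ and (5.3). For Widom–Rowlinson, take any state, restrict it to a large cube, dilate it by $1+3\delta$, and thicken it by $\delta$. Consider the configurations in the thickened set that meet the $\delta$-ball around every dilated point of $P$. They give
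$$(1+3\delta)^dp\ge z\varphi+r(L-\ln2)$$
for large $q$. Now let $q\to\infty$ and then $\delta\to0$.

For the converse, let $N$ be the number of points in a closed cube $U$ of side $\delta$, and let $t\in\mathbb R$. Testing the relative entropy with the function $tN-ze^t\delta^d1_{N>0}$ gives
$$z|U|-H(U)\le\ln2-t\,\mathbb EN+ze^t\delta^d\,\nu(N>0).$$
By (5.1),
$$p\le L\bar G+\delta^{-d}\ln2-tI(\nu)+ze^t\nu(N>0).$$
In particular $I(\nu)/z$ is bounded. Pass to a subsequence along which it tends to $m$. Meeting $U$ is a closed event, so letting $q\to\infty$ and then $\delta\to0$ yields
$$\limsup p/L\le\kappa r+\lambda(e^t\varphi-tm).$$
Taking $t=0$ proves the first two assertions. Then $tm\le(e^t-1)\varphi$ for all $t$, which forces $m=\varphi$. $\square$

### 5.4 Verification of the Peierls-like condition

**Proposition 5.5.** *There is $\theta\in(0,\frac12]$, equal to $\frac12$ for Widom–Rowlinson, with the following property. Suppose that $q$ is large, that $z/L\in[\lambda_*/2,2\lambda_*]$, and that some Gibbs measure $\nu$ has $I(\nu)\le\theta z$. Then $(\mathrm P_g)$ holds with $g=cL$ for Widom–Rowlinson, where $c=c(d)>0$, and with $g=g_0$ for Strauss.*

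*Proof.* Arguing by contradiction, it suffices to take any sequence $q\to\infty$ satisfying the hypotheses and to prove the conclusion along a subsequence. The constant $c$ may depend on that subsequence.

Average $\nu$ over rotations, and pass to a subsequence as in Lemma 5.4. The sea has probability at most $\theta$ in the limit state. By Lemma 5.3, one of the following holds.

**(I)** The model is Widom–Rowlinson, and with positive probability a point of $P$ has a neighbour in $S$.

**(II)** The limit is a mixture of the sea and of close-packed states. Then $p=(\kappa\rho+o(1))L$.

In case (II) all constants below depend only on $d$ and $K$. Fix $C_0$ such that $p\le C_0L$.

**Step 1: reduction.** Fix $\Delta,\gamma,O$. Let $O^*$ be the union of the tiles of $O^+$, and put
$$\Phi'=\Phi_{\Delta\setminus O^*},\qquad W=(\widehat O\cap\Delta)\setminus E(X).$$
For $X\in\mathcal X(\gamma,O)$, the tiles of $O^+\setminus O$ are adjacent to $\gamma$ and are not open. Property (S) gives $\Phi_\Delta(X)\le\Phi'(X)e^{z|W|+C|\gamma|}$. Since $\widehat D\subset W$,
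$$\Phi_\Delta(X)\,e^{\psi|D|}\le e^{C|\gamma|}\,\Phi'(X)\,e^{p|W|}.\tag{5.6}$$

Let $\Omega=\{y\in\Delta:B(y,1)\subset O^*\}$. For a solute configuration $X'\subset\Delta\setminus\widehat D$, set
$$\Theta(X')=\Phi'(X')\,Z(\Omega\setminus E(X')).$$
We claim that
$$\int\Theta(X')\,dX'\le e^{C|\gamma|}Z(\Delta).\tag{5.7}$$
The left side integrates the weight of a configuration made of $X'$, solvent outside $O^*$, and a filling at distance at least $1$ from both. Points in $\widehat D$ belong to the filling, and points outside $O^*$ do not. Cut the remaining tiles, of which there are at most $3^d|\gamma|$, into cells of diameter less than $1$. No cell meets both $X'$ and the filling, so one binary label per cell determines the decomposition. This proves (5.7).

It remains to bound $\int_{\mathcal X(\gamma,O)}\Phi'(X)e^{p|W|}dX$ by $e^{-(g+C)|\gamma|}\int\Theta$. Since $\Theta(X)\ge\Phi'(X)Z(W)$, this is immediate for those $X$ that satisfy
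$$\ln Z(W)\ge p|W|+cL|\gamma|.\tag{5.8}$$
Steps 2 to 4 establish (5.8) in three situations. In the last situation we also modify $X$.

**Step 2: tiles with little room.** Let $v=\min(1/(2C_0),|B(0,1)|)$. Call $i\in\gamma$ *meagre* if $W$ has volume at most $v$ in the tiles of $\{i\}^+$.

Suppose that half the tiles of $\gamma$ are meagre, and choose $m\ge c|\gamma|$ of them with disjoint sets $\{i\}^+$. Remove these sets from $W$, apply Lemma 5.1 to the rest, and put one isolated point in each $W\cap T_i$. Since $|W\cap T_i|\ge1/z$,
$$\ln Z(W)\ge p|W|-pvm+Lm,$$
which gives (5.8).

A tile of $\gamma$ that is not meagre is $v$-mixed for $W$. From now on we may therefore assume that half the tiles of $\gamma$ are not meagre, and hence mixed.

**Step 3: case (I).** There is $\eta>0$ such that, for large $q$, the points of $P$ having a point of $\omega$ at distance in $(\eta,1)$ have intensity at least $\eta$. For each of them choose one such companion uniformly.

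A finite cluster contributes to $G(\omega_W)$ if its point of $P$ lies in $W$. It also contributes if that point lies outside $W$ and its companion lies in $W$. By isotropy and (5.5),
$$\mathbb E\,G(\omega_W)\ge\bar G|W|+c|\gamma|,$$
and (5.2) gives (5.8). This settles case (I), and we assume (II) below.

**Step 4: thin regions.** For $x\in\mathbb R^d$, let $\Sigma_x=\{y:1\le|y-x|\le1+2\varepsilon\}$. In a close-packed state, $S$ has intensity at most $K\rho$. We can therefore fix $\varepsilon\in(0,\frac12)$ such that, for large $q$,
$$\nu(\omega\cap\Sigma_x=\emptyset)\ge1/3.\tag{5.9}$$
Put $\ell=100d/\varepsilon$, and take $R=10\ell$ in Definition 2.1. Split $W$ into $W_1,W_2,W_3$, according to whether the distance to $\widehat\gamma$ lies in $[0,\ell]$, $(\ell,\ell+1]$ or $(\ell+1,\infty)$.

Lemma 5.2 applies to $W_1$, which is covered by $C|\gamma|$ tiles. Before applying it with parameter $v/2$, take a grid with cells of diameter less than $\delta/2$. Discard the cells in which $W_1$ has volume less than $1/z$. This removes volume at most $C/z$ per tile. The lemma and (5.3) now give
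$$\ln Z(W_1)\ge(\kappa L-C)(\rho|W_1|+c|\gamma|)\ge p|W_1|+c_2L|\gamma|.$$
Also $Z(W)\ge Z(W_1)Z(W_3)$ and $Z(W_3)\ge e^{p|W_3|}$. Hence (5.8) holds if $|W_2|\le c_2|\gamma|/(2C_0)$.

**Step 5: exposed points.** Assume now that $|W_2|>c_2|\gamma|/(2C_0)$. A segment from a point of $W_2$ to a point of $X$ must cross $\widehat\gamma$. We can thus choose $m\ge c|\gamma|$ centres $o_j\in\mathbb Z^d$, each obtained by rounding a point of $W_2$, such that
$$|o_j-o_k|\ge10\ell\quad(j\ne k),\qquad t_j:=\operatorname{dist}(o_j,X)\in[2/\varepsilon,\,2\ell].$$
There are at most $e^{C|\gamma|}$ possible lists of centres, and we treat each list separately. Let $x_j$ be the point of $X$ nearest to $o_j$, and put $u_j=(o_j-x_j)/t_j$.

We have $B(x_j,3)\subset O^*$. Indeed, the unit balls centred on the segment from $o_j$ to $x_j+2u_j$ avoid $E(X)$, so each meets an open tile. These tiles form a chain starting in $O$. Thus $B(x_j,3)$ meets a tile of $O$, and every other tile it meets is adjacent to that one.

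If $|x-o_j|\ge t_j$, then $2t_j\,u_j\cdot(x-x_j)\le|x-x_j|^2$. Consequently
$$|x-x_j-\alpha u_j|^2\ge(1-\alpha/t_j)|x-x_j|^2+\alpha^2\qquad(\alpha\ge0).\tag{5.10}$$
Let $b_j=B(x_j+\varepsilon u_j,\varepsilon^2/8)$. This ball contains no point of $X$. By (5.10) with $\alpha=\varepsilon$:

> **(E)** A point of $b_j$ has no neighbours in $X$ other than $x_j$ and neighbours of $x_j$. Its neighbours in $W$ lie in $\Sigma_{x_j}$.

For $J\subset\{1,\dots,m\}$, put $W_J=W\setminus\bigcup_{j\in J}\Sigma_{x_j}$. Apply (5.2) with $F$ equal to $b\ge0$ times the number of empty shells. By (5.9),
$$e^{p|W|}\le e^{-bm/3}\sum_Je^{b|J|}Z(W_J).\tag{5.11}$$

**Step 6: the Widom–Rowlinson model.** Choose in each $b_j$ a cell of a fixed fine grid, of volume $a_0$. There are at most $e^{C|\gamma|}$ lists of cells, and we fix one.

For $j\in J$, add to the $j$-th cell an arbitrary configuration with the colour of $x_j$. By (E), the new solute $X'$ is admissible, and $W_J\subset\Omega\setminus E(X')$. The solvent outside $O^*$ is unaffected. The added points have total weight $e^{za_0|J|}$, and $X$ is recovered by emptying the cells. Therefore
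$$\int\Phi'(X)\,e^{za_0|J|}Z(W_J)\,dX\le\int\Theta .$$
Taking $b=za_0$ in (5.11) gives the factor $2^me^{-za_0m/3}\le e^{-cL|\gamma|}$. This completes the proof for this model.

**Step 7: the Strauss model.** Here we move the points $x_j$. We choose small constants $\varepsilon_1$, $\eta$, $\theta$, in this order, and put $s=\eta^{1/d}$. A solute configuration of nonzero weight has a bounded number of points in each tile.

Call $x_j$ *slack* if it is at distance at least $s$ from the rest of $X$, and if there is a set, of volume at least $\eta$, of positions $x'$ such that
$$s\le|x'-x_j|\le\varepsilon_1,\qquad|x'-o_j|\ge t_j,$$
and $x'$ has the same neighbours in $X\setminus\{x_j\}$ as $x_j$. Otherwise call $x_j$ *tight*. After discarding at most half of the centres, all the $x_j$ are of the same kind.

*Tight points.* Given $o_j$ and the rest of $X$, the tight positions have volume at most $C\eta$. To see this, note first that the positions within $s$ of another point have volume at most $C\eta$. Divide the remaining positions into boundedly many classes, each of diameter at most $\varepsilon_1$ and with a fixed set of neighbours. If a position is tight, the part of its class farther from $o_j$ has volume at most $\eta+|B(0,s)|$. So the tight positions in that class have at most this volume too.

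For $j\in J$, move $x_j$ to a uniform point of $b_j$. By (E), no new neighbours are created, so $\Phi'$ does not decrease. Again $W_J\subset\Omega\setminus E(X')$. We integrate over the old positions and sum over the boundedly many choices of each moved point of $X'$. This gives
$$\int_{\text{tight}}\Phi'(X)Z(W_J)\,dX\le(C\eta)^{|J|}\int\Theta .$$
Taking $e^b=1/(C\eta)$ in (5.11) gives the factor $2^m(C\eta)^{m/3}$. None of the constants so far depends on $\eta$, so this factor is small enough once $\eta$ is small.

*Slack points.* Choose an allowed position $x_j'$ for each $j$, and put
$$A_j^+=B(x_j+u_j,s^2/8)\cap B(x_j,1),\qquad A_j^-=B(x'_j,1)\setminus B(x_j,1).$$
The volume $a=|A_j^+|>0$ depends only on $\eta$ and $d$. By (5.10) with $\alpha=1$, the set $A_j^+$ is at distance at least $1$ from $x'_j$ and from $X\setminus\{x_j\}$. Moving $x_j$ to $x_j'$ therefore makes $A_j^+$ available to the filling, and blocks at most $A_j^-$.

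We show that $\omega$ rarely meets both sets. Let $y\in A_j^+$ and $w\in A_j^-$. The affine function $|\cdot-x_j|^2-|\cdot-x'_j|^2$ is negative at $y$, so
$$0\le|w-x_j|^2-1\le2\varepsilon_1|w-y|.$$
For fixed $|w-y|$, this confines the direction of $w-y$ to a band of spherical measure at most $C\sqrt{\varepsilon_1}$.

In a close-packed state, the balls $B(x,1)$ with $x\in P$ cover space. Hence there is $N_0=N_0(d,K)$ such that, for large $q$, the ball $B(x_j,5)$ contains more than $N_0$ points of $\omega$ with probability at most $2\theta$. The points $y\in\omega$ with at most $N_0$ points in $B(y,3)$ have bounded intensity. By isotropy of their Palm measure,
$$\nu(\omega\text{ meets both }A_j^+\text{ and }A_j^-)\le2\theta+C\sqrt{\varepsilon_1}\,a .\tag{5.12}$$

Apply (5.2) to $U=W\cup\bigcup_jA_j^+$. Let $F$ be $-(\kappa+C_0)L$ times the number of $j$ for which both sets are met. Deleting the points in $A_j^+$ lowers $G$ by at most $\kappa$, and integrating over them contributes at most $e^{za}\le e^{C_0L}$. The penalty thus pays for their deletion.

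Let $X^J$ be $X$ with $x_j$ replaced by $x_j'$ for $j\in J$. After the deletions, the filling avoids $E(X^J)$, where $J$ is the set of indices for which it meets $A_j^+$. Using (5.12), we obtain
$$2^m\sum_JZ\big(\Omega\setminus E(X^J)\big)\ge\exp\Big(p|W|+m\big[pa-(\kappa+C_0)L(2\theta+C\sqrt{\varepsilon_1}\,a)\big]\Big).$$
Since $p\ge\lambda_*L/2$, we can fix $\varepsilon_1$ independently of $\eta$, and then $\theta$ in terms of $a$, so that the bracket is at least $\lambda_*La/4$.

Finally, $\Phi'(X^J)=\Phi'(X)$. Averaging over the allowed positions and integrating over $X$ gives
$$\int_{\text{slack}}\Phi'(X)e^{p|W|}\,dX\le(C/\eta)^m\,e^{-\lambda_*Lam/4}\int\Theta .$$
This is small enough for large $q$. $\square$

### 5.5 End of the proofs

Let $q$ be large. By Lemmas 5.3 and 5.4, all Gibbs measures have $I<\theta z$ at $z=\lambda_*L/2$, and all have $I>\theta z$ at $z=2\lambda_*L$.

The activities admitting a Gibbs measure with $I\le\theta z$ form a closed set. So do those admitting one with $I\ge\theta z$. These two sets cover the interval, so they share a point $z_c$. At $z_c$ there are ergodic Gibbs measures $\nu^\pm$ with
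$$I(\nu^-)\le\theta z_c\le I(\nu^+),$$
and Proposition 5.5 and Theorem 1 apply.

Call an ergodic Gibbs measure at $z_c$ *dense* if it has an infinite open component, and *sparse* otherwise. In the Widom–Rowlinson model, any of the $q$ colours may serve as the solvent in this definition.

**Dense measures.** For Widom–Rowlinson, Theorem 1(b) with $n=1$ shows that a tile is deep with probability at least $1-q^{-c}$. By (S), the solvent has intensity at least $(1-q^{-c})z_c$.

For Strauss, a point of $P$ is solute with probability at least $1-1/q$. If a limit state had a close-packed component, arbitrarily large cubes would consist of near tiles with probability bounded below. This contradicts Theorem 1(b), so every limit state is the sea.

In both models, Lemma 5.4 gives $I=(1+o(1))z_c$.

**Sparse measures.** For Widom–Rowlinson, suppose that a cube of $(n+4)^d$ tiles contains at most one colour. For some choice of the solvent, its central $n^d$ tiles are deep. By Theorem 1(a), this has probability at most $qe^{-cLn/5}$, which is at most $1/q$ for a fixed large $n$.

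For Strauss, the same cube contains no solute with probability at most $e^{-g_0n/5}$, for every $n$.

In both models it follows that no limit state has the sea as a component. Lemmas 5.3 and 5.4 give $I/z_c\le1/(2^d-1)+o(1)$ for Widom–Rowlinson. For Strauss they give $I/z_c\to0$ and $r\to\rho$.

These estimates show that $\nu^+$ is dense and $\nu^-$ is sparse. Their intensities differ, so the pressure is non-differentiable at $z_c$. At every limit point of $z_c/L$, both the sea and another state are optimal. Hence $z_c/L\to\lambda_*$.

Permuting the colours of $\nu^+$ gives $q$ distinct ordered measures, which proves Theorem 2. Substituting $L=\beta$ and $\tilde z_c=z_ce^{\beta K}$ proves Theorem 3. $\square$
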